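\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prob}[Thm]{Problem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Exa}[Thm]{Example}

\begin{document}

\title[The reflection principle in any codimension]
{The reflection principle for holomorphically nondegenerate CR manifolds of any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth CR diffeomorphism between minimal, holomorphically nondegenerate real-analytic generic submanifolds is real-analytic at every point, in any codimension. Moreover, a locally uniform finite number of derivatives suffices. Both statements follow from a regularity theorem for all CR maps into a real-analytic set that do not factor through a holomorphic family. The proof adapts the Jacobian extensions and triangular resolutions of Kim and Zaitsev, and combines them with a continuation theorem for implicit functions along rays.
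\end{abstract}

\maketitle

\section{Introduction}

By the reflection principle of Pinchuk \cite{P75} and Lewy \cite{Le77}, a $C^1$ CR diffeomorphism between real-analytic strictly pseudoconvex hypersurfaces is the restriction of a holomorphic map. Baouendi, Jacobowitz and Treves \cite{BJT85} proved the same conclusion in any codimension for $C^\infty$ CR diffeomorphisms that extend to a wedge, provided the target is essentially finite. The search for the exact hypotheses has led to two conditions.

\begin{Def}
Let $M\subset\C^N$ be a real-analytic generic submanifold, with complex tangent bundle $T^cM=TM\cap iTM$.
\begin{enumerate}
\item $M$ is \emph{minimal} if the sections of $T^cM$ and their iterated brackets span $TM$ at every point.
\item $M$ is \emph{holomorphically nondegenerate} if no nonzero germ of a holomorphic vector field $\sum a_j(z)\,\partial/\partial z_j$ at a point of $M$ is tangent to $M$.
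\end{enumerate}
\end{Def}

Minimality gives the extension to a wedge, by Tumanov's theorem \cite{T88}. It cannot be dropped, as Kossovskiy and Lamel showed \cite{KL18}. Holomorphic nondegeneracy, introduced by Stanton, is much weaker than essential finiteness. Baouendi, Huang and Rothschild \cite{BHR96} found it to be the right condition for algebraic hypersurfaces. This leaves the following question.

\begin{Prob}\label{prob1}
Is every $C^\infty$ CR diffeomorphism between minimal, holomorphically nondegenerate real-analytic generic submanifolds real-analytic?
\end{Prob}

For algebraic hypersurfaces, \cite{BHR96} needs only finitely many derivatives, so one can ask for more.

\begin{Prob}\label{prob2}
Does the same conclusion hold for diffeomorphisms of class $C^k$, with a finite $k$ depending only on the germs of the two manifolds?
\end{Prob}

Problem~\ref{prob1} was solved for hypersurfaces by Merker \cite{Me02}, and for real-algebraic targets by Meylan, Mir and Zaitsev \cite{MMZ03}. To our knowledge it has remained open for real-analytic manifolds of codimension at least two, and Problem~\ref{prob2} has remained open even for real-analytic hypersurfaces.

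For more general CR maps, analyticity on a \emph{dense open subset} was obtained by Forstneri\v c \cite{Fo89}, Damour \cite{Da01} and Mir \cite{Mi17}. Mir identified holomorphic deformations as the obstruction. Analyticity at a prescribed point is known for maps that are finitely nondegenerate at that point \cite{L01}. It is also known for smooth maps between strictly pseudoconvex hypersurfaces of $\C^N$ and $\C^{N'}$ with $N'<2N$ \cite{PS06}. The difficulty at the remaining points is that the reflection identities degenerate there. Their solutions, continued off the source, may then leave the region in which the equations of the target are defined. Further background can be found in \cite{BER99,R03}.

\subsection{Main results}
We answer both problems affirmatively. The answers come from a theorem in which the target is an arbitrary real-analytic subset $M'$ of an open set in $\C^{N'}$. Its hypothesis is modelled on the one in \cite{Mi17}.

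\begin{Def}\label{rigid}
A CR map $f$ from an open subset of $M$ to $M'$ is \emph{deformable at $q$} if near $q$
\[
f(x)=\Phi(x,u(x)),
\]
where $u$ is a CR map into $\C^\kappa$ with $\kappa\ge1$, and $\Phi$ is a holomorphic germ at $(q,u(q))\in\C^N\times\C^\kappa$ satisfying
\[
\operatorname{rank}\partial_u\Phi=\kappa,\qquad \Phi(M\times\C^\kappa)\subset M'.
\]
The map $f$ is \emph{rigid} if it is deformable at no point.
\end{Def}

In the deformable case $u$ can be replaced by any nearby CR map. The resulting maps into $M'$ are therefore no more regular than general CR functions. This is the only obstruction to analyticity.

\begin{Thm}\label{main}
Let $M\subset\C^N$ be a minimal real-analytic generic submanifold, let $M'$ be a real-analytic set, and let $K\subset M$ and $K'\subset M'$ be compact. There is an integer $k$ with the following property. Every rigid CR map $f$ of class $C^k$, from an open subset of $M$ to $M'$, is real-analytic near each point of $K\cap f^{-1}(K')$.
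\end{Thm}

Recall that a real-analytic CR map on $M$ extends holomorphically to a neighborhood in $\C^N$. Our principal application is the following.

\begin{Thm}\label{diffeo}
Let $M\subset\C^N$ and $M'\subset\C^{N'}$ be connected real-analytic generic submanifolds of any codimensions, with $M$ minimal and $M'$ holomorphically nondegenerate. Let $K\subset M$ and $K'\subset M'$ be compact. There is an integer $k$ with the following property. Let $f$ be a $C^k$ CR map from a connected open subset of $M$ to $M'$, and suppose that at one point $q$
\begin{equation}\label{subm}
df(T_qM)=T_{f(q)}M',\qquad df(T^c_qM)=T^c_{f(q)}M'.
\end{equation}
Then $f$ is real-analytic near each point of $K\cap f^{-1}(K')$. In particular, if $f$ is $C^\infty$, it is real-analytic everywhere.
\end{Thm}

Every CR diffeomorphism satisfies \eqref{subm}, so this settles Problems~\ref{prob1} and~\ref{prob2}. Together with the construction in \cite{BHR96}, it gives a complete criterion for minimal manifolds.

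\begin{Cor}\label{iff}
Let $M\subset\C^N$ be a connected minimal real-analytic generic submanifold and let $p\in M$. The following are equivalent.
\begin{enumerate}
\item Every germ at $p$ of a $C^\infty$ CR diffeomorphism from $M$ to a real-analytic generic submanifold of $\C^N$ is real-analytic.
\item Either $M$ is holomorphically nondegenerate, or every germ at $p$ of a $C^\infty$ CR function is real-analytic.
\end{enumerate}
\end{Cor}

\begin{Exa}
The integer $k$ cannot be bounded in terms of the dimensions (compare \cite{BHR96}). In $\C^3$ let
\begin{align*}
M&=\{\Re w+|z_1|^2+|wz_2+z_1^a|^2=0\},\\
M'&=\{\Re w+|z_1|^2+|wz_2|^2=0\}.
\end{align*}
Both are minimal near $0$. The hypersurface $M'$ is strictly pseudoconvex where $w\neq0$, hence holomorphically nondegenerate. Since $|z_1|^2\le|w|$ on $M$, the map $(z_1,z_2+z_1^a/w,w)$ extends to a $C^j$ CR diffeomorphism $(M,0)\to(M',0)$ whenever $j\ge1$ and $a>2j+2$. It is not real-analytic at $0$, because $w$ does not divide $z_1^a$.
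\end{Exa}

\subsection{Triangular resolutions and uniform procedures}
Our method comes from the work of Kim and Zaitsev \cite{KZ20,KZ21} on Kohn's algorithm \cite{K79}, which follows work of Siu \cite{S10}. They avoid taking an uncontrolled radical. Instead they adjoin Jacobian determinants, bound the number of steps by a multiplicity, and arrange the outcome in a triangular system. We apply this scheme to the equations satisfied by a CR map, in order to obtain systems whose complexity does not depend on the map. We use the following variant of their notion, in which the diagonal terms have been reduced to order one.

\begin{Def}
A \emph{triangular resolution} of a holomorphic germ $Y(t)=(Y_1(t),\dots,Y_\ell(t))$ at $t=0$, with vector components $Y_i$, is a system of holomorphic identities
\[
\Psi_i(t,Y_1(t),\dots,Y_i(t))=0,\qquad 1\le i\le\ell,
\]
in which each $\partial\Psi_i/\partial Y_i$ is a square matrix that is invertible at $t=0$.
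\end{Def}

Throughout, \emph{definable} means globally subanalytic (see \S\ref{tame}). The proof consists of three procedures, each uniform in $f$.

\begin{enumerate}
\item[(UP1)] (Jacobian extension.) A system of equations for $f$ with conjugate CR coefficients is enlarged, in a bounded number of steps, to one whose solution sets are manifolds depending holomorphically on the source point.
\item[(UP2)] (Selection of a triangular resolution.) If $f$ is rigid, then at each point of a dense set the jets of $(f,\bar f)$ along Segre chains have a triangular resolution. This resolution belongs to a fixed definable family.
\item[(UP3)] (Continuation along rays.) A solution of such a system in one variable continues along most rays, to a distance that depends only on a bound for a jet of fixed order.
\end{enumerate}

The precise statements are Propositions~\ref{closure}, \ref{triangle} and~\ref{rays}. The point of (UP3) is that the distance does not depend on the size of the Jacobian of the system, which may be arbitrarily small. In \S\ref{proofcor} the three procedures yield the following description of rigid maps.

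\begin{Cor}\label{family}
Let $M,M'$ be as in Theorem~\ref{main}, and let $p_0\in M$, $p_0'\in M'$. There are neighborhoods $U_0$ of $p_0$ in $M$ and $U_0'$ of $p_0'$ in $\C^{N'}$, an integer $k_0$, and a definable family $\mathcal F$ of maps, with the following property. If $f$ is a rigid $C^{k_0}$ CR map from an open subset of $U_0$ to $M'\cap U_0'$, then every point of its domain has a neighborhood on which $f$ is a member of $\mathcal F$.
\end{Cor}

\begin{proof}[Proof of Theorem~\ref{main}]
By Tamm's theorem with parameters, recalled as (D3) in \S\ref{tame}, there is $k\ge k_0$ such that a member of $\mathcal F$ is real-analytic near every point near which it is $C^k$. This proves the theorem for points of $U_0$ that are mapped into $U_0'$. Finitely many products $U_0\times U_0'$ cover $K\times K'$, and we take the largest of the corresponding integers.
\end{proof}

Theorem~\ref{diffeo} and Corollary~\ref{iff} are deduced in \S\ref{appl}.

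\section{Preliminaries}

\subsection{Complexification, wedges and chains}
We work near $p_0=0$ and $p_0'=0$. We may assume that $M$ is not open in $\C^N$. Let $n$ be its CR dimension and $m$ its real dimension. Real-analytic coordinates $x$ identify $M$ with a neighborhood of $0$ in $\R^m\subset\C^m$. Let $z(x)$ be the holomorphic extension of the inclusion $M\to\C^N$, and put $\zeta(x)=\overline{z(\bar x)}$.

After a linear change of $z=(z',z'')\in\C^n\times\C^{N-n}$, both $(z',\zeta)$ and $(z,\zeta')$ are coordinates on $\C^m$ near $0$. Define
\begin{align*}
L_j&=\partial/\partial z_j', & T_l&=\partial/\partial\zeta_l &&\text{in the coordinates }(z',\zeta),\\
\bar L_j&=\partial/\partial \zeta_j', & \bar T_l&=\partial/\partial z_l &&\text{in the coordinates }(z,\zeta').
\end{align*}
A function on $M$ is CR if the $\bar L_j$ annihilate it. We call it \emph{anti-CR} if the $L_j$ do. For $g$ anti-CR and $f$ CR put
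\[
j^rg=(T^\alpha g)_{|\alpha|\le r},\qquad j^rf=(\bar T^\alpha f)_{|\alpha|\le r}.
\]
These are again anti-CR and CR, respectively. For every vector field $X$,
\begin{equation}\label{total}
Xg=\sum_l (X\zeta_l)\,T_lg,\qquad Xf=\sum_l (Xz_l)\,\bar T_lf .
\end{equation}
We write $H=(f,\bar f)$ and $j^rH=(j^rf,j^r\bar f)$. A real-analytic function on $M$ is identified with its holomorphic extension in $x$.

\begin{Lem}[Tumanov \cite{T88}; see also \cite{BER99}]\label{wedge}
For every neighborhood $U$ of $p$ in $M$ there are $r_0>0$ and an open convex circular cone $\Gamma\subset\R^m\setminus\{0\}$ with the following property. Each bounded continuous CR function on $U$ extends holomorphically to
\[
\W=\{x\in\C^m:|x-p|<r_0,\ \Im x\in\Gamma\},
\]
continuously up to $\overline\W$ and without increase of the sup norm.
\end{Lem}

This is the usual statement pulled back by $z(x)$. Indeed, since $M$ is generic, a suitable $\W$ is mapped into Tumanov's wedge. Anti-CR functions extend to the conjugate wedge.

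We also use the boundary uniqueness theorem: a function holomorphic in $\W$, continuous up to the edge and zero on an open part of the edge, vanishes identically. In particular, on a connected open subset of $M$, a CR function is either identically zero or has nowhere dense zero set.

Given fields $X_1,\dots,X_\ell$ among the $L_j,\bar L_j$, the \emph{chain} with origin $x_0$ and times $t\in\C^\ell$ is the sequence $x_i=\exp(t_iX_i)(x_{i-1})$. The iteration of reflection identities along such Segre chains goes back to \cite{BER96}. The next lemma is a form of the usual commutator proof of Chow's theorem.

\begin{Lem}\label{chain}
There are fields $X_1,\dots,X_\ell$ as above, an integer $\sigma\ge1$, and a holomorphic map $t(x,s,V)$ near $0\in\C^m\times\C\times\C^m$ with $t(x,0,V)=0$, such that the chain with origin $x$ and times $t(x,s,V)$ ends at $x+s^\sigma V$.
\end{Lem}

\begin{proof}
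By minimality there are iterated brackets $Z_1,\dots,Z_m$ of the $L_j,\bar L_j$ that form a basis at $0$. Let $l_i$ be their lengths. The corresponding group commutators $C_i(\tau)$ are compositions of flows for times $\pm\tau$, and
\[
C_i(\tau)(x)=x+\tau^{l_i}Z_i(x)+O(\tau^{l_i+1}).
\]
Let $\sigma$ be a common multiple of the $l_i$. The composition of the $m$ maps $C_i((1+u_i)s^{\sigma/l_i})\circ C_i(s^{\sigma/l_i})^{-1}$ sends $x$ to $x+s^\sigma G(x,s,u)$, where $G$ is holomorphic and
\[
G(x,0,u)=\sum_i\big((1+u_i)^{l_i}-1\big)Z_i(x).
\]
Solve $G=V$ for $u$ by the implicit function theorem.
\end{proof}

After rescaling $s$ and $V$, we may assume that $t(x,s,V)$ is holomorphic near $\{|s|\le1,\ |V|\le c_0\}$ for small $x$, with values in any prescribed neighborhood of $0$.

\subsection{Definable families and controlled functions}\label{tame}
A set is \emph{definable} if it is definable in the structure $\R_{\rm an}$. A definable family consists of the fibers of one definable set. Definability is preserved by first-order constructions, such as projections, closures and derivatives. We need three further facts.
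\begin{enumerate}
\item[(D1)] The members of a definable family have a bounded number of connected components, and these components form a definable family \cite{DM96}.
\item[(D2)] A definable set is measurable, and it has an interior point if its measure is positive \cite{DM96}.
\item[(D3)] For each definable family of functions there is $k$ such that a member which is $C^k$ near a point is real-analytic near that point \cite{DM94}.
\end{enumerate}

After a dilation, $M'$ is given in the unit polydisc by $\rho(w,\bar w)=0$. Here $\rho(w,\omega)$ is holomorphic near the closed unit polydisc of $\C^{2N'}$, and $\rho(w,\bar w)$ is real. Let $U_0'$ be the polydisc of radius $1/2$. From now until the end of \S\ref{proofcor}, $f$ takes values in $M'\cap U_0'$.

The variables $x$, $t$, and those standing for values of $f$ and $\bar f$, are called \emph{bounded}. They range over closed polydiscs centered at $0$. The polydiscs for $x$ and $t$ will be shrunk finitely many times, independently of $f$, and $U_0$ is a real ball inside the last one for $x$. All other variables, such as those standing for derivatives, are \emph{free}.

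An \emph{admissible} function is a polynomial in the free variables whose coefficients are holomorphic near the closed polydisc of the bounded ones. An admissible function constructed from $f$ is \emph{controlled} if it lies in a finite-dimensional space that does not depend on $f$. Control is preserved by a bounded number of sums, products, derivatives and conjugations. Each such space is a definable family.

\subsection{Functions of bounded valency}
We call a holomorphic function \emph{$p$-valent} if it is constant or takes each value at most $p$ times. The following is a classical consequence of Montel's theorem.

\begin{Lem}\label{valent}
Let $G\subset\C$ be a domain, let $K_2\subset G$ be compact, and let $p\ge1$.
\begin{enumerate}
\item For each infinite compact set $K_1\subset G$ there is $C$ such that $\sup_{K_2}|g|\le C\sup_{K_1}|g|$ for all $p$-valent $g$ on $G$.
\item If $G$ is an annulus centered at $0$ and containing the unit circle, there are $p'$ and $C$ such that $\sup_{K_2}|g|\le C\max_{|l|\le p'}|c_l|$ for all $p$-valent $g=\sum c_lu^l$ on $G$.
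\end{enumerate}
\end{Lem}

\begin{proof}
Let $g_j$ be nonconstant and $p$-valent, with $|g_j|\le1$ on $K_1$. Pass to a subsequence along which the points of $g_j^{-1}\{0,1\}$, at most $2p$ in number, converge in the Riemann sphere. By Montel's theorem a further subsequence converges off a finite set, either to a holomorphic function or to $\infty$. The bound on $K_1$ excludes $\infty$. By the maximum principle the subsequence is bounded on $K_2$. This proves (1).

For (2), we may enlarge $K_2$ so that it contains the unit circle. If (2) fails, there are $p$-valent $g_j$ with $\sup_{K_2}|g_j|=1$ whose Laurent coefficients all tend to $0$. By (1) a subsequence converges locally uniformly. Its limit is nonzero but has zero Laurent series, which is absurd.
\end{proof}

\section{Multiplicity bounds and Jacobian extension}

Consider admissible functions of $(a,w)$, where $w\in\C^{N'}$ is one group of bounded variables and $a$ denotes all the others. For $\psi=(\psi_1,\dots,\psi_\kappa)$ with $\kappa<N'$, and a set $I$ of $\kappa+1$ indices, put
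\[
J_IG=\frac{\partial(\psi_1,\dots,\psi_\kappa,G)}{\partial w_I}.
\]
We call $J_{I_1}\cdots J_{I_l}G$ an \emph{iterated Jacobian of length $l$}.

\begin{Lem}\label{mult}
For each finite-dimensional space $E$ of admissible functions there is an integer $\mu$ with the following property. Let $\psi_1,\dots,\psi_\kappa,G\in E$. Suppose that at a point $(a,w^0)$ the $\psi_i$ vanish and have independent $w$-differentials. Let $V$ be the germ of $\{w:\psi(a,w)=0\}$ at $w^0$. If $G(a,\cdot)|_V\not\equiv0$, then its order at $w^0$ is at most $\mu$, and some iterated Jacobian of $G$ of length at most $\mu$ is nonzero at $(a,w^0)$.
\end{Lem}

\begin{proof}
The case $\kappa=N'$ is trivial. For $\kappa<N'$, the operators $J_I$ are vector fields tangent to $V$ that span its tangent space. So the order in question is the least length of an iterated Jacobian that is nonzero at $(a,w^0)$.

Regard the coefficients of $\psi$ and $G$ in a basis of $E$ as additional free variables. The ring of functions holomorphic near a closed polydisc is Noetherian \cite{Fr67}, and so is a polynomial ring over it. Hence the ideal generated by all the iterated Jacobians is generated by those of length at most some $\mu$. If these vanish at a point, then all of them do.
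\end{proof}

We can now state (UP1). In it, the anti-CR map $g$ has $\bar f$ as its first group of components, and its other components correspond to free variables.

\begin{Pro}\label{closure}
Let $f$ be a $C^1$ CR map and $g$ a $C^{N'}$ anti-CR map on a nonempty open set $U\subset M$. Let $R_i(x,g,w)$ be finitely many controlled functions with $R_i(x,g(x),f(x))=0$ on $U$. Then there are a nonempty open set $U_1\subset U$ and controlled functions $\psi=(\psi_1,\dots,\psi_\kappa)$, $0\le\kappa\le N'$, such that the following hold for $x\in U_1$.
\begin{enumerate}
\item The functions $\psi_i(x,j^{N'-1}g(x),\cdot)$ vanish at $f(x)$ and have independent differentials there. Let $V_x$ be the germ of their zero set at $f(x)$.
\item Each $R_i(x,g(x),\cdot)$ vanishes on $V_x$.
\item For a splitting $w=(w',w'')\in\C^{N'-\kappa}\times\C^\kappa$ of the coordinates, $V_x$ is the germ of a graph $w''=h(z(x),w')$, where $h$ is holomorphic on a product of polydiscs.
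\end{enumerate}
\end{Pro}

\begin{proof}
Let $D_j$ be the derivation that acts as $\bar L_j$ on $x$, acts on the jet variables of $g$ according to \eqref{total}, and annihilates $w$. Write $y(x)$ for the point formed by $x$, the jets of $g$ at $x$, and $w=f(x)$. Since $\bar L_jf=0$, if a function vanishes at $y(x)$ for all $x$ in an open set, then so do its $D_j$-derivatives.

We construct $\psi$ one function at a time, starting with $\kappa=0$. Suppose that $\psi_1,\dots,\psi_\kappa$ satisfy (1) on the current open set, and that $\psi_i$ involves only $j^{i-1}g$. The functions $R_i$ and $D_j\psi_i$ vanish at every $y(x)$. If they all vanish on every $V_x$, we stop. This is automatic when $\kappa=N'$.

Otherwise one of them, say $G$, does not vanish on some $V_x$. By Lemma~\ref{mult}, some iterated Jacobian of $G$ of bounded length is not identically zero along $y$. Take one of least length. That length is positive, so the Jacobian has the form $J_IG'$, where $G'$ vanishes identically along $y$. Put $\psi_{\kappa+1}=G'$, and pass to the open set on which $J_IG'(y(x))\ne0$. The new function is controlled and involves only $j^\kappa g$. After at most $N'$ steps we stop, and then (1) and (2) hold.

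To prove (3), fix $q$ in the final open set. For $x$ near $q$, the implicit function theorem gives $V_x$ as the germ of a graph
\[
w''=h(x,w')=h^\sharp\big(x,j^{N'-1}g(x),w'\big)
\]
over a fixed polydisc, with $h^\sharp$ holomorphic. The functions $D_j\psi_i$ vanish on the whole graph, by the identity theorem. Applying $\bar L_j$ to the identity $\psi(x,j^{N'-1}g(x),w',h(x,w'))=0$ gives $\psi_{w''}\,\bar L_jh=0$. So $h(\cdot,w')$ is CR.

By Lemma~\ref{wedge}, $h(\cdot,w')$ extends to a wedge independent of $w'$. The extension is holomorphic in $w'$, because the extension operator is linear and bounded. On the other hand, $j^{N'-1}g$ extends to the conjugate wedge, and hence so does $h$, through $h^\sharp$. By the edge-of-the-wedge theorem, $h$ is holomorphic near $(q,f'(q))$, where $f'$ is the $w'$-part of $f$. As $\bar L_jh=0$, it is a function of $(z,w')$. Shrinking the open set completes the proof.
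\end{proof}

\section{Existence of uniform triangular resolutions}

We first apply Proposition~\ref{closure} twice. The use of a second reflection is due to Forstneri\v c \cite{Fo89} and Zaitsev \cite{Z99}, and the resulting alternative on an open set is in the spirit of \cite{Da01,Mi17,LM18}. What we need in addition is that the equations are controlled. For sphere targets, identities independent of the map appear in \cite{MZ21}.

\begin{Pro}\label{step}
There is an integer $r$ with the following property. Let $f$ be a rigid CR map of class $C^{2N'}$. Every nonempty open subset of its domain contains a point $q$ near which $f$ is real-analytic and for which the following holds. For each $j$ there is a controlled $\C^{N'}$-valued function $\Theta$ such that
\begin{equation}\label{refl}
\Theta\big(x,t,j^rH(x),f(\exp(tL_j)x)\big)=0
\end{equation}
for $(x,t)\in\C^m\times\C$ near $(q,0)$, and the derivative $\Theta_w$ in the last argument is invertible at $(x,t)=(q,0)$.
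\end{Pro}

\begin{proof}
\emph{First reflection.} Apply Proposition~\ref{closure} with $g=\bar f$ and $R=\rho(w,\bar f)$. We obtain $\psi$, $V_x$ and $h$. The conjugate germ $\overline{V_x}$ is the zero set of the controlled conjugate system $\tilde\psi(x,j^{N'-1}f(x),\omega)$. It is also the graph $\omega''=\tilde h(\zeta(x),\omega')$, where $\tilde h(\zeta,\omega')=\overline{h(\bar\zeta,\bar\omega')}$. Since $\rho(\cdot,\bar f(x))$ vanishes on $V_x$, the function $\rho(f(x),\cdot)$ vanishes on $\overline{V_x}$.

Apply Lemma~\ref{mult} to $\tilde\psi$ and $\rho$, with $\omega$ as the distinguished variable and $w$ among the parameters. It gives $\mu$, independent of $f$, such that $\rho(w,\cdot)$ vanishes on $\overline{V_x}$ as soon as
\begin{equation}\label{Ralpha}
\partial_{\omega'}^\alpha\,\rho\big(w,\omega',\tilde h(\zeta(x),\omega')\big)\Big|_{\omega'=\overline{f'(x)}}=0,\qquad|\alpha|\le\mu .
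\end{equation}
The left-hand sides are controlled functions of $w$, $\bar f(x)$ and the quantities
\[
g_\beta(x)=(\partial^\beta_{\omega'}\tilde h)\big(\zeta(x),\overline{f'(x)}\big),\qquad1\le|\beta|\le\mu,
\]
which we treat as free variables. The $g_\beta$ are anti-CR and as smooth as $f$. The equations \eqref{Ralpha} hold for $w=f(x)$.

\emph{Second reflection.} Apply Proposition~\ref{closure} again, now with $g=(j^{N'-1}\bar f,(g_\beta))$, and with the $R_i$ consisting of $\psi$ and the left-hand sides of \eqref{Ralpha}. On a smaller open set we obtain a controlled system $\psi^*$, germs $V_x^*\subset V_x$, and a holomorphic graphing function $h^*$.

If $w\in V_x^*$ is close to $f(x)$, then $\rho(w,\cdot)$ vanishes on the connected graph of $\tilde h(\zeta(x),\cdot)$. This graph contains $\bar w$, because $w\in V_x$. Hence $V_x^*\subset M'$. If $\dim V_x^*>0$, then $\Phi(z,u)=(u,h^*(z,u))$, in the corresponding order of the coordinates, shows that $f$ is deformable. Therefore $\dim V^*_x=0$. This means that $f=h^*$ is real-analytic, and that $\psi^*$ has $N'$ components with $\psi^*_w$ invertible along $f$. Fix $q$ in this open set.

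\emph{Elimination of the $g_\beta$.} Let $P_0(x)$ be the determinant of $\partial\tilde\psi/\partial\omega''$ at $\omega=\bar f(x)$. It is nonzero near $q$. By implicit differentiation and \eqref{total}, each component of $j^{N'-1}g(x)$ has the form $P/P_0^b$. Here $P$ and $P_0$ are controlled functions of $(x,j^rH(x))$, and $r$ and $b$ are independent of $f$.

The flow of $L_j$ preserves $\zeta$, so $j^{N'-1}g$ is constant along it. With $x_1=\exp(tL_j)x$, we therefore have
\[
\psi^*\big(x_1,j^{N'-1}g(x),f(x_1)\big)=0 .
\]
The function $\psi^*$ is a polynomial of bounded degree in its free variables. Substituting the fractions $P/P_0^b$ for these variables and multiplying by a fixed power of $P_0$ gives \eqref{refl}.
\end{proof}

We call the points $q$ given by Proposition~\ref{step} \emph{regular}. They are dense in the domain of $f$. Fix the fields $X_1,\dots,X_\ell$ of Lemma~\ref{chain}. For a regular point $q$, let $x_0=q,x_1,\dots,x_\ell$ be the chain with small times $t$, and put
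\[
Y_i(t)=j^{(\ell-i)r}H(x_i),\qquad0\le i\le\ell .
\]
Thus $Y_0$ is constant and $Y_\ell=H(x_\ell)$. The next statement is (UP2).

\begin{Pro}\label{triangle}
The germ $Y=(Y_1,\dots,Y_\ell)$ has a triangular resolution $\Psi(t,Y)=0$, whose components are controlled functions of $(q,Y_0,t,Y)$. In particular, $\partial\Psi/\partial Y$ is invertible at $(0,Y(0))$.
\end{Pro}

\begin{proof}
Consider one step $x_1=\exp(tL_j)x$ and an integer $b\le\ell r$. Use $(x_1,t)$ as coordinates, and apply $\bar T^\alpha$ in $x_1$ to \eqref{refl}. By \eqref{total}, for $1\le|\alpha|\le b$ we get
\[
\Theta_w\cdot(\bar T^\alpha f)(x_1)+\Theta_\alpha\big(x,t,j^{r+|\alpha|}H(x),j^{|\alpha|-1}f(x_1)\big)=0
\]
with $\Theta_\alpha$ controlled. Add to these equations \eqref{refl} itself and the equations $j^b\bar f(x_1)=j^b\bar f(x)$. The result is a square controlled system for $j^bH(x_1)$ in terms of $(x,t,j^{b+r}H(x))$. Its Jacobian matrix is block triangular, with diagonal blocks equal to $\Theta_w$ or to the identity. So it is invertible at $(q,0)$.

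Conjugation gives such a system for a step along $\bar L_j$. Let $\Psi_i$ be the system for the $i$-th step of the chain, with $b=(\ell-i)r$.
\end{proof}

\section{Continuation along rays}

This section is independent of CR geometry. Let $\Delta$ be the unit disc and $\B$ the unit ball of $\C^{n_1}$. Let $\Psi_\lambda\colon\Delta\times\B\to\C^{n_1}$ be a definable family of holomorphic maps, and put
\[
X^\circ_\lambda=\{(s,y):\Psi_\lambda(s,y)=0,\ \det\partial_y\Psi_\lambda(s,y)\ne0\}.
\]
A \emph{branch} is a holomorphic function $\varphi(s)$, or a germ of one, whose graph lies in $X_\lambda^\circ$. The following is (UP3).

\begin{Pro}\label{rays}
There is an integer $k_1$, depending only on the family, with the following property. For all $A\ge1$ and $\eps>0$ there is $\delta>0$ such that, for every $\lambda$, each branch $\varphi$ at $0$ with
\[
\varphi(0)=0,\qquad|\varphi^{(j)}(0)|\le A\quad(1\le j\le k_1)
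\]
continues as a branch along the segment $[0,\delta e^{i\theta}]$, for all $\theta\in[0,2\pi]$ outside a set of measure at most $\eps$.
\end{Pro}

We drop the subscript $\lambda$. All constants below are independent of it. The closure $X$ of $X^\circ$ in $\Delta\times\B$ is the union of those irreducible components of $\{\Psi=0\}$ that meet $X^\circ$. So $X$ is an analytic curve and $X\setminus X^\circ$ is discrete. By (D1), one integer $D_0$ bounds both the cardinality of $X\setminus X^\circ$ and the cardinalities of the fibers of $X^\circ$ over $\Delta$.

The $j$-th derivative of the local branches is a definable holomorphic map on $X^\circ$. By (D1) again, each of its components has at most $p_j$ isolated points in any level set, with $p_j$ independent of $\lambda$. In particular, the components of the $j$-th derivative of a branch on a domain are $p_j$-valent.

\begin{Lem}\label{extend}
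There are $D\ge D_0$ and $\eta\in(0,1)$ with the following property. For each $\lambda$ there is a set $\Sigma\subset\C$ of at most $D$ points, with $0\in\Sigma$, such that the following holds for $d(s)=\operatorname{dist}(s,\Sigma)$. Every branch at a point $s_0\notin\Sigma$ with $|s_0|\le1/2$ and $|\varphi(s_0)|\le1/4$ extends as a branch to the disc $|s-s_0|<\eta d(s_0)$.
\end{Lem}

\begin{proof}
Let $\varpi$ be the push-forward to $\Delta$ of the measure $\frac i2\sum dy_j\wedge d\bar y_j$ on $X^\circ$. It has no atoms, and its total mass is at most $\pi n_1p_0$. Put $c=1/(32D_0)$, and call an open disc \emph{heavy} if its $\varpi$-measure is at least $\pi c/8$. The radii of the heavy discs have a positive infimum.

Choose heavy discs one after another. Each is to be disjoint from the preceding ones, with radius at most twice the infimum of the radii of all heavy discs that are disjoint from the preceding ones. The process stops after a bounded number of steps. Let $\Sigma$ consist of $0$, the centers of the chosen discs, and the projection of $X\setminus X^\circ$.

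Put $r_1=d(s_0)/3$. The disc $|s-s_0|<r_1$ is not heavy. Otherwise it would meet a chosen disc. The first such disc would have radius at most $2r_1$, so its center would be at distance less than $d(s_0)$ from $s_0$.

We claim that $\varphi$ continues along every radius of the disc $|s-s_0|<cr_1$. This proves the lemma with $\eta=c/3$. As long as $|\varphi|\le3/4$, the continuation is unobstructed. Indeed, the cluster set of the graph at the end of a half-open segment is a nonempty connected subset of a finite fiber of $X$, and so it is a single point of $X^\circ$. If the claim fails, $|\varphi|$ therefore reaches $3/4$ on one of these radii.

In the coordinates $(\xi,y)$ with $\xi=(s-s_0)/r_1$, the lifted radius then contains points with $|y|=\frac14+2cj$ for $0\le j\le 1/(4c)$. The balls of radius $c$ about these points are disjoint and lie in $\{|\xi|<2c\}\times\B$. By Lelong's inequality \cite{C89}, $X$ has area at least $\pi c^2$ in each of them, hence at least $\pi c/4$ in total. The form $\frac i2d\xi\wedge d\bar\xi$ contributes at most $4\pi c^2D_0=\pi c/8$ to this area. So the disc $|s-s_0|<r_1$ is heavy, a contradiction.
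\end{proof}

\begin{proof}[Proof of Proposition~\ref{rays}]
For a branch at $s$, let $m_k(s)$ be the maximum of $|\varphi'|,\dots,|\varphi^{(k)}|$ on the closed disc with center $s$ and radius $\eta d(s)/4$. Constants $C_k$ depend only on $k$ and on the family.

\emph{Step 1: neighboring discs.} If $|s|\le1/2$, $|\varphi(s)|\le1/4$ and $|s'-s|\le\eta d(s)/4$, then
\begin{equation}\label{harnack}
m_k(s')\le C_k\,m_k(s).
\end{equation}
Indeed, $\varphi$ is a branch on the disc of radius $\eta d(s)$ about $s$. The disc defining $m_k(s')$ lies in the concentric disc of radius $3\eta d(s)/4$. So Lemma~\ref{valent}(1) applies, after rescaling, to the components of $\varphi',\dots,\varphi^{(k)}$. No derivatives are lost in \eqref{harnack}.

\emph{Step 2: annuli.} Call a radius $\tau>0$ \emph{clear} if no point of $\Sigma$ has modulus in $(\tau/2,2\tau)$. Then $\tau/2\le d(s)\le\tau$ on the circle $|s|=\tau$. Let $[a,b]\subset(0,1/2]$ consist of clear radii. Suppose that $\varphi$ is a branch along $[a,b]e^{i\theta}$, and that
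\begin{equation}\label{small}
|\varphi(\tau e^{i\theta})|\le1/8,\qquad\tau\,m_1(\tau e^{i\theta})\le c_1\qquad(a\le\tau\le b),
\end{equation}
where $c_1>0$ is a small constant depending only on the family. We claim that for each $k$ there is $k^+\ge k$, depending only on $k$ and the family, such that
\begin{equation}\label{annulus}
m_k(\tau e^{i\theta})\le C_k\,m_{k^+}(ae^{i\theta})\qquad(a\le\tau\le b).
\end{equation}

Going $D$ times around the circle $|s|=\tau$ takes a bounded number of steps of the kind allowed in Step~1. By induction on these steps, if $c_1$ is small, $\varphi$ continues along this path with $|\varphi|\le1/4$ and
\begin{equation}\label{circle}
m_k\le C_k\,m_k(\tau e^{i\theta}).
\end{equation}
There are at most $D$ germs of branches at any point. So the continuation returns to the initial germ after at most $D$ turns.

Put $\nu=D!$. By Lemma~\ref{extend}, $\varphi$ is a single-valued holomorphic function of $u=s^{1/\nu}$ over the annulus $(1-\eta/2)\tau<|s|<(1+\eta/2)\tau$. The functions obtained for nearby values of $\tau$ agree. Hence
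\[
\varphi=\sum_{l\in\mathbb Z}\gamma_l\,s^{l/\nu},\qquad
\varphi^{(j)}=\sum_{l\in\mathbb Z}(l/\nu)_j\,\gamma_l\,s^{l/\nu-j},
\]
with coefficients $\gamma_l$ independent of $\tau\in[a,b]$. Here $(\cdot)_j$ is the falling factorial.

The components of $\varphi^{(j)}$ are $\nu p_j$-valent as functions of $u$. By Lemma~\ref{valent}(2) there is $p_j'$ such that, for $(1-\eta/4)\tau\le|s|\le(1+\eta/4)\tau$,
\[
|\varphi^{(j)}(s)|\le C_j\max_{|l-j\nu|\le p_j'}\big|(l/\nu)_j\,\gamma_l\big|\,\tau^{l/\nu-j}.
\]
We bound the terms on the right, for $1\le j\le k$.

If $l\le j\nu$, the term is nonincreasing in $\tau$. By Cauchy's estimate over $|s|=a$ and \eqref{circle}, it is at most $C_j\,m_j(ae^{i\theta})$.

If $j\nu<l\le j\nu+p_j'$, put $j'=\lceil l/\nu\rceil\le j+p_j'$. Then $(l/\nu)_{j'}\neq0$ and $a^{l/\nu-j'}\ge1$. Cauchy's estimate for $\varphi^{(j')}$ over $|s|=a$, together with \eqref{circle}, gives $|\gamma_l|\le C_j\,m_{j'}(ae^{i\theta})$. Moreover $\tau^{l/\nu-j}\le1$.

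This proves \eqref{annulus} with $k^+=k+\max_{j\le k}p'_j$.

\emph{Step 3: conclusion.} Let $k_1$ be obtained from $1$ by applying the map $k\mapsto k^+$ a total of $D+1$ times. Discard the angles $\theta$ that are within $\eps/(2D)$ of the argument of a nonzero point of $\Sigma$. They have measure at most $\eps$. For every other $\theta$ we have $d(\tau e^{i\theta})\ge\eps_1\tau$ for all $\tau>0$, where $\eps_1>0$ depends only on $\eps$ and $D$.

The radii that are not clear form at most $D$ intervals, of total logarithmic length at most $D\log4$. Along our ray these intervals are crossed in a number of steps \eqref{harnack} that is bounded in terms of $\eps$. The clear radii form at most $D+1$ intervals, and on each of them we can use \eqref{annulus}. All sufficiently small radii $\tau$ are clear and satisfy $m_{k_1}(\tau e^{i\theta})\le2A$.

Combining these estimates, we obtain a constant $A_*\ge2A$, depending only on $A$, $\eps$ and the family, with the following property. If $\varphi$ is a branch along $(0,b]e^{i\theta}$ with $b\le1/2$, and \eqref{small} holds for $0<\tau\le b$, then $m_1\le A_*$ on this segment.

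Choose $\delta<1/2$ with $2A_*\delta\le\min(1/8,c_1)$. Let $b$ be the supremum of those $\tau\le\delta$ for which $\varphi$ continues along $(0,\tau]e^{i\theta}$ with $m_1\le2A_*$. Then $b>0$, and \eqref{small} holds below $b$. So in fact $m_1\le A_*$ below $b$. By Lemma~\ref{extend} the branch continues beyond $b$, and $m_1$ is continuous along the ray. Hence $b=\delta$.
\end{proof}

\section{Proof of Corollary~\ref{family}}\label{proofcor}

\emph{A definable family of arcs.} Let $q$ be a regular point of a rigid map $f$, and let $\Psi$ and $Y$ be as in Proposition~\ref{triangle}. For $|V|<c_0$ put
\begin{align*}
\Psi_\lambda(s,y)&=\Psi\big(t(q,s,V),\,Y(0)+y/4\big),\\
\varphi(s)&=4\big(Y(t(q,s,V))-Y(0)\big).
\end{align*}
Then $\varphi$ is a branch at $0$ with $\varphi(0)=0$. The parameter $\lambda$ consists of $q$, $V$, $Y_0$, $Y(0)$ and the coefficients of $\Psi$ in a fixed finite-dimensional space.

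Now let $\lambda$ take all values for which $q\in U_0$, $|V|<c_0$, and the bounded components of $Y_0$ and $Y(0)$ lie in $U_0'$. This gives a definable family on $\Delta\times\B$ that is independent of $f$. Let $k_1$ be given for it by Proposition~\ref{rays}, and put $k_0=\max(2N',\ell r+k_1)$.

For any $\lambda$ and any $s_1\in\Delta$, consider the set
\[
\{(\tau,y):0<\tau<1,\ (\tau s_1,y)\in X^\circ_\lambda\}.
\]
It is a real curve on which $\tau$ is a local analytic coordinate. So each of its connected components is the graph of a real-analytic function $y(\tau)$ on an interval. Suppose that this interval is $(0,1)$. Let $w(\tau)$ be the part of $Y(0)+y(\tau)/4$ that occupies the position of $f$ in the last block. We call
\[
\{(q+\tau^\sigma s_1^\sigma V,\ w(\tau)):0<\tau<1\}\subset\C^m\times\C^{N'}
\]
an \emph{arc} over the open segment from $q$ to $q+s_1^\sigma V$. By (D1), the arcs form a definable family independent of $f$.

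\emph{Most segments carry arcs of $f$.} Let $f$ be rigid and of class $C^{k_0}$, and let $p$ be a point of its domain. Extend $f$ to a wedge $\W$ at $p$ as in Lemma~\ref{wedge}. By the identity theorem in $\tau$:
\begin{itemize}
\item[$(*)$] If an arc lies over a segment in $\W$ and has a nontrivial subarc in the graph of $f|_\W$, then the whole arc lies in that graph.
\end{itemize}
For a regular point $q$ near $p$, let $\Omega_q$ be the set of $b\in\W$ such that the graph of $f$ over the open segment $(q,b)$ is an arc. The extension to $\W$ agrees near $q$ with the holomorphic germ of $f$ at $q$. This germ is definable, so $\Omega_q$ is definable by $(*)$.

At $s=0$ all points of the chain equal $q$. Hence the derivatives of $\varphi$ at $0$ up to order $k_1$ are bounded in terms of the $C^{k_0}$ norm of $f$ near $p$. Let $A\ge1$ be such a bound, valid for all $V$ and all regular $q$ near $p$.

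Let $\gamma>0$ be the proportion of the volume of a ball centered at $0\in\C^m$ that is occupied by $\{\Im V\in\Gamma\}$. Take $\delta$ from Proposition~\ref{rays} for this $A$ and for $\eps=\pi\gamma/2$. Decrease $\delta$ so that $\delta^\sigma c_0<r_0/2$, and put
\[
\mathcal C=\{V\in\C^m:|V|<\delta^\sigma c_0,\ \Im V\in\Gamma\}.
\]
Then $q+\mathcal C\subset\W$ for real $q$ near $p$.

Fix $V$ with $|V|<c_0$, and let $s_1=\delta e^{i\theta}$. For $\theta$ outside a set of measure at most $\eps$, the branch $\varphi$ continues along $[0,s_1]$ and defines an arc. By Lemma~\ref{chain}, this arc agrees with the graph of $f$ for small $\tau$. If moreover $s_1^\sigma V\in\mathcal C$, then $(*)$ gives $q+s_1^\sigma V\in\Omega_q$. Integrating over $V$, and using the invariance of volume under $V\mapsto e^{i\sigma\theta}V$, we obtain
\begin{equation}\label{most}
\vol\big((q+\mathcal C)\setminus\Omega_q\big)\le\frac{\eps}{2\pi\gamma}\vol\mathcal C=\frac14\vol\mathcal C .
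\end{equation}

Choose a ball $B\subset M$ centered at $p$, so small that \eqref{most} holds for all regular $q\in B$, and that
\[
\vol\big((q+\mathcal C)\cap(q_0+\mathcal C)\big)>\tfrac12\vol\mathcal C\qquad(q,q_0\in B).
\]
By \eqref{most} and (D2), the set $\Omega_q\cap\Omega_{q_0}$ has an interior point whenever $q,q_0\in B$ are regular.

\emph{Recovering the graph of $f$.} Fix one regular point $q_0\in B$, with its data $\Psi$ and $Y(0)$. By the implicit function theorem there are small $s_0,\eps_0>0$ such that, for $|V|<c_0$, the system $\Psi(t(q_0,s_0,V),Y)=0$ has exactly one solution with $|Y-Y(0)|<\eps_0$. The last block of this solution is $H(q_0+s_0^\sigma V)$. Therefore the graph $S_0$ of $f$ over $\W\cap\{|x-q_0|<s_0^\sigma c_0\}$ belongs to a definable family independent of $f$. The parameters of this family are the data at $q_0$, the numbers $s_0,\eps_0$, and the finitely many numbers that describe $\W$.

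For $i=0,1$, let $S_{i+1}$ be the union of all arcs that lie over segments in $\W$ and have a nontrivial subarc in $S_i$. The sets $S_1$ and $S_2$ are given by fixed first-order formulas in the same parameters. By $(*)$, both lie in the graph of $f|_\W$.

The set $S_1$ contains the graph of $f$ over $(q_0,b)$ for every $b\in\Omega_{q_0}$. Hence it contains the graph over the interior of $\Omega_{q_0}$. Now let $q\in B$ be regular, and let $b$ be an interior point of $\Omega_q\cap\Omega_{q_0}$. The graph of $f$ over $(q,b)$ is an arc, and its part near $b$ lies in $S_1$. So this arc lies in $S_2$, and $(q,f(q))\in\overline{S_2}$.

The regular points are dense in $B$, and $f$ is continuous on $\overline\W$. Consequently
\[
\operatorname{graph}(f|_B)=\overline{S_2}\cap(B\times\C^{N'}).
\]
As all the parameters, including the center and radius of $B$, vary, the right-hand side runs through a definable family independent of $f$. Let $\mathcal F$ consist of those members that are graphs of maps on $B$. This proves Corollary~\ref{family}. \qed

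\section{Proofs of Theorem~\ref{diffeo} and Corollary~\ref{iff}}\label{appl}

\begin{proof}[Proof of Theorem~\ref{diffeo}]
By Theorem~\ref{main}, it suffices to show that a $C^2$ map $f$ as in the statement is rigid.

First we show that \eqref{subm} holds on a dense open set. Let $n'$ be the CR dimension of $M'$. Condition \eqref{subm} is equivalent to
\[
\operatorname{rank}(\bar T_lf)=N',\qquad\operatorname{rank}(L_jf)=n'.
\]
To see this, note that $(\bar T_lf)$ is the matrix of the complex-linear extension of $df$ to $\C^N$. The map it induces from $\C^N/T^cM$ to $\C^{N'}/T^cM'$ is the complexification of the map $TM/T^cM\to TM'/T^cM'$.

By \eqref{total} and Lemma~\ref{wedge}, the minors of both matrices extend holomorphically to a wedge at each point. By boundary uniqueness, the interior of the set where either given rank condition fails is closed in the domain of $f$. That domain is connected and both conditions hold at $q$, so each of these interiors is empty.

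Let $\rho_1,\dots,\rho_{d'}$ be real local defining functions of $M'$ with independent differentials, and let $\bar L'_j$ be a real-analytic basis of its CR vector fields. Since $M'$ is holomorphically nondegenerate, it is finitely nondegenerate off a proper real-analytic subset \cite[Chapter~XI]{BER99}. This means that the vectors $\bar L'^\alpha(\partial_w\rho_i)$ span $\C^{N'}$ there.

Suppose that $f=\Phi(x,u(x))$ on an open set, as in Definition~\ref{rigid}. The map $f$ is open wherever \eqref{subm} holds. So this open set contains a point $q_1$ at which \eqref{subm} holds and such that $M'$ is finitely nondegenerate at $f(q_1)$. The vector function $v(x)=\Phi_{u_1}(x,u(x))$ is CR and nowhere zero. Differentiating $\rho_i(\Phi,\bar\Phi)=0$ in $u_1$ gives
\[
(\partial_w\rho_i)(f(x))\cdot v(x)=0 .
\]
By \eqref{subm}, near $q_1$ there are continuous $(0,1)$ vector fields $Z_j$ on $M$ with $df(Z_j)=\bar L'_j\circ f$. They annihilate $v$. Applying them repeatedly gives $(\bar L'^\alpha\partial_w\rho_i)(f(x))\cdot v(x)=0$ for all $\alpha$ and $i$. Each step uses only first derivatives of $f$ and $v$. Hence $v(q_1)=0$, a contradiction.
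\end{proof}

\begin{proof}[Proof of Corollary~\ref{iff}]
Assume (2), and let $f$ be a germ as in (1). If all smooth CR germs at $p$ are real-analytic, there is nothing to prove. Otherwise $M$ is holomorphically nondegenerate. The image of $f$ is minimal, so Theorem~\ref{diffeo} applies to $f^{-1}$. Thus $f^{-1}$ and $f$ are real-analytic.

For the converse we follow \cite{BHR96}. Suppose that (2) fails. Then there is a smooth CR germ $g$ with $g(p)=0$ that is not real-analytic. Since $M$ is connected, there is also a nonzero holomorphic vector field $Z$ near $p$ that is tangent to $M$ \cite[Chapter~XI]{BER99}. Its complex flow preserves $M$. So for small $\eps>0$,
\[
f(x)=\exp(\eps g(x)Z)(x)
\]
is a germ of a smooth CR diffeomorphism of $M$.

Suppose that $f$ is real-analytic. A suitable component $G(x,\tau)$ of $\exp(\eps\tau Z)(x)-f(x)$ is a nonzero convergent series, and $G(x,g(x))=0$. The series $G$ has only finitely many formal roots $\tau(x)$ vanishing at $p$. By Artin's approximation theorem \cite{A68}, each of them converges. In particular, the Taylor series $g_0$ of $g$ converges.

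Write $G(x,g_0+\tau)=\tau^jG_1(x,\tau)$ with $G_1(x,0)\not\equiv0$. The CR germ $g-g_0$ is flat at $p$ and nonzero, so it is nonzero on a dense set near $p$. Hence $G_1(x,g-g_0)=0$. It follows that the nonzero analytic germ $G_1(x,0)$ is flat, which is impossible. Thus $f$ is not real-analytic, and (1) fails.
\end{proof}

\begin{thebibliography}{MMZ03}

\bibitem[A68]{A68} M. Artin, On the solutions of analytic equations, \emph{Invent. Math.} 5 (1968), 277--291.

\bibitem[BER96]{BER96} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, Algebraicity of holomorphic mappings between real algebraic sets in $\C^n$, \emph{Acta Math.} 177 (1996), 225--273.

\bibitem[BER99]{BER99} M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton Math. Series 47, 1999.

\bibitem[BHR96]{BHR96} M. S. Baouendi, X. Huang, L. P. Rothschild, Regularity of CR mappings between algebraic hypersurfaces, \emph{Invent. Math.} 125 (1996), 13--36.

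\bibitem[BJT85]{BJT85} M. S. Baouendi, H. Jacobowitz, F. Treves, On the analyticity of CR mappings, \emph{Ann. of Math.} 122 (1985), 365--400.

\bibitem[C89]{C89} E. M. Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem[Da01]{Da01} S. Damour, On the analyticity of smooth CR mappings between real-analytic CR manifolds, \emph{Michigan Math. J.} 49 (2001), 583--603.

\bibitem[DM94]{DM94} L. van den Dries, C. Miller, Extending Tamm's theorem, \emph{Ann. Inst. Fourier} 44 (1994), 1367--1395.

\bibitem[DM96]{DM96} L. van den Dries, C. Miller, Geometric categories and o-minimal structures, \emph{Duke Math. J.} 84 (1996), 497--540.

\bibitem[Fo89]{Fo89} F. Forstneri\v c, Extending proper holomorphic mappings of positive codimension, \emph{Invent. Math.} 95 (1989), 31--61.

\bibitem[Fr67]{Fr67} J. Frisch, Points de platitude d'un morphisme d'espaces analytiques complexes, \emph{Invent. Math.} 4 (1967), 118--138.

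\bibitem[KZ20]{KZ20} S.-Y. Kim, D. Zaitsev, Triangular resolutions and effectiveness for holomorphic subelliptic multipliers, \emph{Adv. Math.} 387 (2021).

\bibitem[KZ21]{KZ21} S.-Y. Kim, D. Zaitsev, $q$-effectiveness for holomorphic subelliptic multipliers, arXiv preprint, December 2021.

\bibitem[K79]{K79} J. J. Kohn, Subellipticity of the $\bar\partial$-Neumann problem on pseudo-convex domains: sufficient conditions, \emph{Acta Math.} 142 (1979), 79--122.

\bibitem[KL18]{KL18} I. Kossovskiy, B. Lamel, On the analyticity of CR-diffeomorphisms, \emph{Amer. J. Math.} 140 (2018), 139--188.

\bibitem[L01]{L01} B. Lamel, A reflection principle for real-analytic submanifolds of complex spaces, \emph{J. Geom. Anal.} 11 (2001).

\bibitem[LM18]{LM18} B. Lamel, N. Mir, Convergence and divergence of formal CR mappings, \emph{Acta Math.} 220 (2018), 367--406.

\bibitem[Le77]{Le77} H. Lewy, On the boundary behavior of holomorphic mappings, \emph{Accad. Naz. Lincei} 35 (1977), 1--8.

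\bibitem[Me02]{Me02} J. Merker, On envelopes of holomorphy of domains covered by Levi-flat hats and the reflection principle, \emph{Ann. Inst. Fourier} 52 (2002), 1443--1523.

\bibitem[MMZ03]{MMZ03} F. Meylan, N. Mir, D. Zaitsev, Holomorphic extension of smooth CR-mappings between real-analytic and real-algebraic CR-manifolds, \emph{Asian J. Math.} 7 (2003); arXiv:math/0201267.

\bibitem[Mi17]{Mi17} N. Mir, Holomorphic deformations of real-analytic CR maps and analytic regularity of CR mappings, \emph{J. Geom. Anal.} 27 (2017), 1920--1939.

\bibitem[MZ21]{MZ21} N. Mir, D. Zaitsev, Unique jet determination and extension of germs of CR maps into spheres, \emph{Trans. Amer. Math. Soc.} 374 (2021); arXiv:2008.07194.

\bibitem[P75]{P75} S. I. Pinchuk, On the analytic continuation of holomorphic mappings, \emph{Mat. Sb.} 98 (1975), 416--435.

\bibitem[PS06]{PS06} S. Pinchuk, A. Sukhov, Extension of CR maps of positive codimension, arXiv:math/0610065.

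\bibitem[R03]{R03} L. P. Rothschild, Mappings between real submanifolds in complex space, arXiv:math/0304015.

\bibitem[S10]{S10} Y.-T. Siu, Effective termination of Kohn's algorithm for subelliptic multipliers, \emph{Pure Appl. Math. Q.} 6 (2010), 1169--1241.

\bibitem[T88]{T88} A. E. Tumanov, Extension of CR-functions into a wedge from a manifold of finite type, \emph{Mat. Sb.} 136 (1988), 128--139.

\bibitem[Z99]{Z99} D. Zaitsev, Algebraicity of local holomorphisms between real-algebraic submanifolds of complex spaces, \emph{Acta Math.} 183 (1999), 273--305.

\end{thebibliography}

\end{document}
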